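\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\An}{\mathrm{An}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

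\title{Twisted complexes and analytic moduli of perfect complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

MSC Classes: 32G13, 14G22, 14D23, 14F08

\begin{abstract}
We construct the moduli stack of perfect complexes on an arbitrary proper analytic space. We first cut finite-dimensional versal families out of the space of twisted complexes, and then show that the stack of perfect complexes is locally geometric in two settings: (1) compact complex spaces; (2) proper rigid analytic spaces over a non-archimedean field of any characteristic. The space need not be algebraic, smooth or reduced. As an application we prove the representability of the Picard functor of proper rigid spaces, with no hypothesis on the characteristic or on formal models.
\end{abstract}

\section{Introduction}

A twisted complex presents a perfect complex by finitely many matrices of functions subject to a quadratic equation. Block, Holstein and Wei \cite{BHW} showed that these objects, which go back to Toledo and Tong \cite{TT}, compute a homotopy limit of dg-categories, and deduced that twisted perfect complexes form a stack. Here we use the same presentation to put coordinates on the moduli of perfect complexes.

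Let $X$ be a \emph{proper analytic space}. By this we mean a compact complex space, or a proper rigid space over a complete, non-trivially valued non-archimedean field. Consider the higher stack
$$
\cM_X:\ T\longmapsto\{\text{perfect complexes on }X\times T\}.
$$
The basic question is whether $\cM_X$ is covered by smooth finite-dimensional charts.

For smooth proper schemes this is a theorem of To\"en and Vaqui\'e \cite{TV07}, and Lieblich \cite{Lie} treated complexes without negative self-extensions on proper schemes. Holstein and Porta \cite{HP} compared such stacks with their analytic counterparts when $X$ is algebraic. The algebraic constructions rest on a generator of the derived category or on Artin's algebraization theorem, and they do not apply to a general analytic space. Indeed the dg-category of a compact complex manifold is saturated only if the manifold is an algebraic space \cite{TV08}, and coherent sheaves need not have global resolutions by vector bundles \cite{Voi}.

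Our main result, Theorem \ref{thm: main}, answers the question: \emph{for every proper analytic space $X$ the stack $\cM_X$ is locally geometric.} In particular every perfect complex on $X$ belongs to a finite-dimensional analytic family which is versal at all of its points. In the non-archimedean case the charts have no boundary, and they contain all perfect complexes defined over all complete extensions of the ground field.

We deduce in Theorem \ref{thm: picard} that \emph{the Picard functor of a proper rigid space $X$ over $k$, with $H^0(X,\cO_X)=k$ and a rational point, is represented by a rigid analytic group.}

\begin{rmk}
Over $\C$, versal deformations were constructed by Forster and Knorr \cite{FK} for vector bundles and by Siu and Trautmann \cite{ST} for coherent sheaves. The extension to complexes on compact manifolds motivates the work of Behrend and Getzler \cite{BG}, and Bondal and Rosly \cite{BR} name it as an intended application of superconnections. Wei \cite{Wei} developed the deformation theory of cohesive modules on compact manifolds. We know of no earlier proof that $\cM_X$ is locally geometric for general non-algebraic $X$.
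\end{rmk}

\begin{rmk}
Hartl and L\"utkebohmert \cite{HL} constructed the Picard variety of a smooth proper rigid space with a strictly semistable formal model over a discretely valued field. Warner's thesis \cite{War} treats representability in characteristic zero by an analytic version of Artin's criteria. See \cite{Heu} for a discussion of the problem. In their setting Hartl and L\"utkebohmert also determine the structure of the identity component, which we do not address.
\end{rmk}

Our strategy is that of Kuranishi: we solve the Maurer-Cartan equation on a slice for the gauge action. In the non-archimedean case a chart around each classical point is not enough, because small discs around the classical points do not form an admissible cover. We have to construct charts over $k$ through points defined over an arbitrary complete extension $K$. The key observation is that the explicit formulas for twisted complexes give a parametrix over $K$ which is a norm limit of $K$-linear combinations of operators defined over $k$. Such a parametrix can be spread out. Singular complex spaces need a separate argument, which exhibits $\cM_X$ as a retract of a stack built from manifolds.

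In Section \ref{section: review} we review geometric stacks and twisted complexes. In Section \ref{subsection: covers} we choose suitable covers of $X$, in Section \ref{subsection: parametrix} we construct the parametrix, and in Section \ref{subsection: versal} we construct versal families. In Section \ref{subsection: stack} we prove the main theorem, and in Section \ref{subsection: picard} we apply it to the Picard functor.

\section{A review of analytic stacks and twisted complexes}\label{section: review}

\subsection{A quick review of geometric stacks}

Throughout, $k$ is either $\C$ or a complete, non-trivially valued non-archimedean field. If $k=\C$, let $\An$ be the category of Hausdorff complex spaces. Otherwise let $\An$ be the category of separated, good, strictly $k$-analytic spaces \cite{Ber}, which contains the affinoid and the proper rigid spaces. In that case sheaves of modules are taken in the G-topology, and \'etale and smooth morphisms are understood in Berkovich's sense, so they have no boundary. Over $\C$ the condition ``without boundary'' is vacuous. An \emph{extension} of $k$ is a complete valued field extension $K$; if $k=\C$ this means $K=\C$. A \emph{stack} is an \'etale sheaf of $\infty$-groupoids on $\An$.

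\begin{defi}[cf.\ \cite{Sim}, \cite{PY}]
A morphism of stacks $F\to G$ is \emph{$0$-geometric} if for every $T\in\An$ over $G$ the fibre product $F_T$ belongs to $\An$ and has no boundary over $T$. It is then called smooth if each $F_T\to T$ is smooth.

For $n\geq1$ the morphism is \emph{$n$-geometric} if each $F_T$ has an \emph{atlas}, that is, a smooth $(n-1)$-geometric epimorphism $U\to F_T$ with $U\in\An$ without boundary over $T$. It is \emph{smooth} if $U$ can be chosen smooth over $T$.

\emph{Geometric} means $n$-geometric for some $n$. A stack is geometric if it is geometric over the point, and \emph{locally geometric} if it is a union of geometric open substacks.
\end{defi}

Geometric morphisms are stable under composition and base change and have geometric diagonals. For $n\geq 1$, being $n$-geometric is \'etale local on the target.

\begin{defi}
A \emph{small extension} is a surjection $A'\to A$ of finite local $k$-algebras whose kernel is killed by the maximal ideal. A morphism $F\to G$ is \emph{formally smooth} if for every small extension each point of $F(A)\times_{G(A)}G(A')$ comes from $F(A')$, possibly after a finite \'etale extension of $A'$.
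\end{defi}

Smooth morphisms are formally smooth, as one sees by lifting to an atlas. We use the following standard facts.

\begin{enumerate}
\item[(S1)] A formally smooth morphism in $\An$ without boundary is smooth. A smooth surjection in $\An$ has sections \'etale locally. For the non-archimedean case see \cite{Duc}, Chapters 5 and 6.
\item[(S2)] Let $p:Y\to X$ be a morphism of proper analytic spaces and let $T\in\An$. The derived direct image along $p\times\mathrm{id}_T$, which we also denote by $Rp_*$, preserves $D^-_{\mathrm{coh}}$ and commutes with base change in $T$, including passage to $K$-points of $T$. If $X$ is a point it preserves perfect complexes. These are the finiteness theorems of Grauert and Kiehl \cite{KV,Kie}.
\item[(S3)] Let $Y$ be a compact complex manifold of dimension $d$ and $f:Y\times T\to T$ the projection. For $N\in D^-_{\mathrm{coh}}(Y\times T)$ the trace gives $\Map(N,\omega_{Y\times T/T}[d])\simeq\Map(Rf_*N,\cO_T)$ \cite{RRV}.
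\end{enumerate}

\subsection{A criterion for geometricity}

Let $X$ be a proper analytic space. We write $\cM_X(T)$ for the $\infty$-groupoid of objects of $\Perf(X\times T)$. This is a stack; see \cite{Mat} for non-archimedean descent. It is the union of the open substacks $\cM_X^\ell$ of complexes with Tor-amplitude in $[-\ell,\ell]$. The following lemma is well known, cf.\ \cite{TV07}.

\begin{lemma}\label{lemma: linear}
Let $P$ be a complex of finite free $\cO_T$-modules in degrees $\geq-n$, with $n\geq 0$. The stack $\mathbb V(P):T'\mapsto\Map(\cO_{T'},P_{T'})$ is $(n+1)$-geometric over $T$, and the closed subspace $Z^0(P)$ of cocycles in the vector bundle $P^0$ is an atlas. If $P$ lies in degrees $\leq0$, then $\mathbb V(P)$ is smooth over $T$.
\end{lemma}
\begin{proof}
For $n=0$ we have $\mathbb V(P)=Z^0(P)$. In general $Z^0(P)\to\mathbb V(P)$ is a torsor under $\mathbb V((\sigma^{<0}P)[-1])$, where $\sigma^{<0}$ is the stupid truncation. This stack is smooth and $n$-geometric by induction.
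\end{proof}

\begin{prop}\label{prop: criterion}
The diagonal of $\cM_X^\ell$ is geometric. Suppose that for every extension $K$ and every $\cE\in\Perf(X_K)$ there are a space $U\in\An$ without boundary, a formally smooth morphism $U\to\cM_X$, and a point of $U(K)$ at which the family is isomorphic to $\cE$. Then these morphisms are smooth and jointly an epimorphism, and each $\cM^\ell_X$ is geometric.
\end{prop}
\begin{proof}
Let $\cE_1,\cE_2\in\cM^\ell_X(T)$ and let $f:X\times T\to T$ be the projection. By (S2), $Rf_*(\cE_1^\vee\otimes\cE_2)$ is locally a complex $P$ as in Lemma \ref{lemma: linear} with $n=2\ell$, and $\mathbb V(P)$ is the stack of morphisms $\cE_1\to\cE_2$. The isomorphisms form an open substack, because the support of a cone is closed and $f$ is proper. This proves the first claim.

Replace each $U$ by the preimage of $\cM^\ell_X$, and let $T\to\cM^\ell_X$ be given. The fibre product $U\times_{\cM_X}T$ is a stack of isomorphisms over $U\times T$. It has an atlas $W$ which is a disjoint union of open subsets of spaces $Z^0(P)$. The morphism $W\to T$ has no boundary and is a composite of formally smooth morphisms. By (S1) it is smooth, so $U\to\cM^\ell_X$ is smooth.

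Let $t\in T$ have completed residue field $K$, and choose $U$ for the fibre at $t$. The given isomorphism over $K$ is represented by a cocycle in $P^0\otimes K$, so $t$ lies in the image of $W$. By (S1) the morphism $T\to\cM^\ell_X$ lifts to $U$ on an \'etale neighbourhood of $t$.
\end{proof}

\subsection{Twisted complexes on an ordered cover}

We use only increasing multi-indices, so that a cochain has finitely many components. Let $\cW=(W_i)$ be a finite, totally ordered cover of an analytic space $Y$ by open sets or analytic domains, with repetitions allowed. For $I=(i_0<\dots<i_p)$ let $W_I$ be the intersection, and let $x_I$ be a symbol of degree $p$. Given bounded graded vector bundles $E_i$ and $E'_i$ on each $W_i$, put
$$
C^n(\cW;E,E')=\bigoplus_{I=(i_0<\dots<i_p)}x_I\,\Gamma\big(W_I,\Hom^{n-p}(E_{i_p},E'_{i_0})\big).
$$
Cochains are composed using the Koszul sign rule and $x_{i_0\dots i_j}x_{i_j\dots i_p}=x_{i_0\dots i_p}$, all other products of symbols being zero. There is a derivation $\delta$ with $\delta^2=0$, given by $\delta x_I=\sum(-1)^jx_{I'}$. Here $I'$ runs over the multi-indices obtained from $I$ by inserting an index in a position $j$ with $0<j\leq p$. These are the signs of \cite{BHW}, Section 4.3. Write $\mu(a)=\delta a+a^2$.

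\begin{defi}[\cite{TT}, \cite{BHW}]
A \emph{twisted complex} is a pair $(E,a)$ with $a\in C^1(\cW;E,E)$, such that $\mu(a)=0$ and each $a_{ij}:(E_j,a_j)\to(E_i,a_i)$ is a quasi-isomorphism. Twisted complexes form a dg-category $\Tw(\cW)$. The differential of a morphism $u:(E,a)\to(E',a')$ is $Du=\delta u+a'u-(-1)^{|u|}ua$.
\end{defi}

A complex of vector bundles $(G,d)$ gives a \emph{constant} twisted complex $\underline G$, with twisting cochain $\sum x_id+\sum_{i<j}x_{ij}$. Its endomorphisms form the ordinary \v Cech complex of $\End(G)$.

Let $m$ be the smallest index, let $\cW'$ be the remaining family, and put $y=\sum_jx_{mj}$. We can write $a=x_ma_m+y\varphi+a'$ with $a'$ a cochain on $\cW'$. Since $\delta y=-y\sum_{m<i<j}x_{ij}$, the Maurer-Cartan equation says that $a_m^2=0$, that $\mu(a')=0$, and that
$$
\varphi:(E,a')\longrightarrow\underline{E_m}
$$
is a closed morphism of degree zero on the family $W_m\cap\cW'$. Cochains decompose in the same way, and
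\begin{equation}\label{eq: cone}
D(x_mu+yw+u')=x_m[a_m,u]+y(\varphi u'-u\varphi-Dw)+Du'.
\end{equation}
The analogous formula holds for morphisms between two twisted complexes. We obtain the ordered version of the descent statement of \cite{BHW}.

\begin{prop}\label{prop: twisted}
There is a functor $\Tw(\cW)\to\Perf(Y)$, compatible with pullback. If all $W_I$ are Stein, or all are affinoid, it is quasi-fully faithful, and its essential image consists of the complexes which are represented on each $W_i$ by a bounded complex of vector bundles.
\end{prop}
\begin{proof}
We use induction on the number of sets. For one set the claim follows from the vanishing of higher cohomology. In general $\varphi$ glues $(E_m,a_m)$ to the perfect complex defined by $a'$ on the union of $\cW'$, and this defines the functor. Under the stated hypothesis every gluing isomorphism comes from some $\varphi$, by induction, and (\ref{eq: cone}) is the Mayer-Vietoris formula for $R\Hom$.
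\end{proof}

\section{Versal families of twisted complexes}

In this section $X$ is either a compact complex \emph{manifold} or an arbitrary proper rigid space.

\subsection{Covers with split \v Cech complexes}\label{subsection: covers}

If $k=\C$ and $W\subset X$ is open, let $B(W)$ be the Banach algebra of bounded holomorphic functions on $W$. Otherwise $W$ will be affinoid and $B(W)=\cO(W)$. In the non-archimedean case a \emph{compact} operator means a norm limit of operators of finite rank.

\begin{lemma}\label{lemma: covers}
There are finite covers $\cU=(U_i)$ and $\cV=(V_i)$ of $X$ by coordinate balls, respectively affinoids, with $U_i\subset V_i$ and the following properties.
\begin{enumerate}
\item The restrictions $B(V_I)\to B(U_I)$ are compact.
\item Let $W$ be a member of $\cU$ or $\cV$, and let $(W_j)$ be a finite family of such members which covers $X$. Then the augmented \v Cech complex
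$$
0\to B(W)\to\bigoplus_jB(W\cap W_j)\to\bigoplus_{j<j'}B(W\cap W_{jj'})\to\cdots
$$
has a bounded $k$-linear contraction.
\end{enumerate}
\end{lemma}
\begin{proof}
In the non-archimedean case properness gives affinoid covers with $U_i\Subset V_i$. Affinoid algebras are Banach spaces of countable type, and closed subspaces of such spaces have closed complements (\cite{BGR}, Section 2.7). There is a surjection from a Tate algebra onto $B(V_I)$ whose composite with the restriction is compact \cite{Kie}. This surjection splits linearly, which gives (1). Likewise (2) follows from Tate's acyclicity theorem.

Over $\C$ take concentric balls $U_i\Subset V_i\Subset V_i^+$, relatively compact in a coordinate ball. Montel's theorem gives (1). By Sard's theorem we can choose the radii so that any collection of the boundary spheres meets transversally. Then every intersection $W'$ of members of $\cU$ and $\cV$ has piecewise smooth strictly pseudoconvex boundary. On such a domain Range and Siu \cite{RS} construct a linear solution operator for $\bar\partial$, defined on bounded smooth closed $(0,q)$-forms with $q\geq1$, which is bounded in the supremum norm.

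Let $\mathcal D^q(W')$ be the normed space of smooth $(0,q)$-forms $f$ such that $f$ and $\bar\partial f$ are bounded. By the result just quoted, the complex $0\to B(W')\to\mathcal D^0(W')\to\mathcal D^1(W')\to\cdots$ has a bounded contraction. A smooth partition of unity on $X$ subordinate to $(W_j)$ gives a bounded contraction of the augmented \v Cech complex of each $\mathcal D^q$. The \v Cech-Dolbeault double complex now gives (2).
\end{proof}

\subsection{A parametrix}\label{subsection: parametrix}

Fix an extension $K$ of $k$. For a Banach space $V$ over $k$ write $V_K=V\widehat\otimes_kK$.

\begin{defi}
An operator $V_K\to V'_K$ is \emph{approximable} if it is a limit, in operator norm, of finite sums $\sum c_jS_j$ with $c_j\in K$ and $S_j:V\to V'$ bounded and $k$-linear.
\end{defi}

Over $\C$ every bounded operator is approximable. In general approximable operators are closed under sums and composition. We also speak of approximable operators between the images of approximable idempotents, and we extend these by zero to the ambient spaces. There are two sources of examples.
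\begin{enumerate}
\item[(E1)] If $V$ is a Banach algebra, multiplication by an element of $V_K$ is approximable.
\item[(E2)] If $r$ is compact and defined over $k$, then $Sr$ is approximable for \emph{every} bounded $K$-linear operator $S$.
\end{enumerate}
For (E2) in the non-archimedean case, approximate $r$ by a finite sum $\sum v_j\otimes\lambda_j$ defined over $k$, and then approximate the finitely many vectors $Sv_j$.

Let $(E,a)$ be a twisted complex on the cover $\cV_K$ of $X_K$; over $\C$ we assume that it is restricted from the balls $V_i^+$. Write $E_i$ as the image of an idempotent $e_i\in B(V_i)_K\otimes\End^0(F_i)$, where $F_i$ is a finite-dimensional graded $k$-vector space. Then
$$
\cA=\bigoplus_Ix_I\,B(V_I)\otimes\Hom(F_{i_p},F_{i_0})
$$
is a Banach dg-algebra \emph{over $k$}, with differential $\delta$. The idempotent $e=\sum x_ie_i\in\cA_K^0$ satisfies $\delta e=0$ and $eae=a$. Put $\eps(u)=eue$ and $D=\delta+[a,\cdot\,]$. These are commuting approximable operators on $\cA_K$. Let $r$ denote restriction from $\cV$ to $\cU$.

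\begin{prop}\label{prop: parametrix}
Every $\cE\in\Perf(X_K)$ is represented by a twisted complex $(E,a)$ as above with the following properties.
\begin{enumerate}
\item The map $r$ from $(\eps\cA_K,D)$ to the corresponding Banach complex on $\cU$ is a homotopy equivalence, with approximable inverse and homotopies.
\item There are approximable operators $h=\eps h\eps$ of degree $-1$ and $q$ of degree $0$ such that $q$ has finite rank, $\beta=Dh$ is idempotent, and
\begin{equation}\label{eq: hodge}
Dh+hD=\eps-q.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
All homotopy equivalences in this proof are taken in the additive category of approximable operators. We use repeatedly that a complex is contractible if it has a finite, degreewise split filtration with contractible quotients.

By Proposition \ref{prop: twisted} we can represent $\cE$ on the doubled cover $\cV\sqcup\cV$, in which the first copy precedes the second. Over $\C$ we do this on the balls $V_i^+$ and restrict. In both cases the transition maps are homotopy equivalences whose inverses and homotopies have coefficients in the algebras $B(\,\cdot\,)_K$. Let $(E,a)$ be the restriction to the second copy. For a subfamily $\cW$ of $\cV\sqcup\cV$ or of $\cV\sqcup\cU$, let $C_b(\cW)$ be the Banach complex of endomorphisms on $\cW$.

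Let $m$ be the smallest index of $\cW$, and suppose that the remaining family $\cW'$ still covers $X$. We claim that $C_b(\cW)\to C_b(\cW')$ is a homotopy equivalence. By (\ref{eq: cone}) its kernel is the shifted cone of the composite
$$
\End(E_m)\longrightarrow\Hom(\underline{E_m},\underline{E_m})\xrightarrow{\ \circ\,\varphi\ }\Hom\big((E,a'),\underline{E_m}\big),
$$
where the last two terms are Banach cochains on $W_m\cap\cW'$. Filter the cone of the first map by the degree in $\End(E_m)$. The quotients are direct summands of finite sums of the complexes in Lemma \ref{lemma: covers}(2), extended to $K$, so they are contractible. Filter the second map by \v Cech degree. On the quotients it is composition with the transition maps $a_{mj}$, which is a homotopy equivalence by (E1). This proves the claim. The symmetric argument applies to the largest index.

Removing indices one at a time, we find that the horizontal arrows in the commutative diagram
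$$
\begin{array}{ccccc}
C_b(\cV)&\longleftarrow&C_b(\cV\sqcup\cV)&\longrightarrow&C_b(\cV)\\
\big\|&&\big\downarrow&&\big\downarrow{\scriptstyle r}\\
C_b(\cV)&\longleftarrow&C_b(\cV\sqcup\cU)&\longrightarrow&C_b(\cU)
\end{array}
$$
are homotopy equivalences. The left column refers to the first copy and the right column to the second. This proves (1).

Let $r'$ be a homotopy inverse of $r$ and put $L=r'r$. Then $L=\eps L\eps$ is a compact chain map, and $Dh_0+h_0D=\eps-L$ for an approximable $h_0=\eps h_0\eps$. Riesz theory (see \cite{Ser} in the non-archimedean case) gives, for large $n$, a decomposition into closed subcomplexes
$$
\cA_K=\ker(1-L)^n\oplus\operatorname{im}(1-L)^n.
$$
The first summand is finite-dimensional and lies in $\eps\cA_K$, and $1-L$ is invertible on the second. Let $q$ be the projection onto the first summand. Let $G$ be zero on the first summand and $(1-L)^{-1}$ on the second.

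The relation $q(1-L)^n=0$ shows that $q$ has the form $Sr$, and we have $G=1-q+Gr'r$. So $q$ and $G$ are approximable by (E2). They commute with $D$ and $\eps$, hence $h=(1-q)h_0G$ satisfies (\ref{eq: hodge}). Finally $qh=0$ gives $DhDh=D(\eps-q-Dh)h=Dh$.
\end{proof}

\begin{rmk}
The use of a compact restriction map is the classical argument of Cartan-Serre and Kiehl. What we need in addition is that $r'$ and $h_0$ are finite expressions in multiplication operators and in \v Cech contractions for $\cO_X$, the latter being defined over $k$.
\end{rmk}

\subsection{The Kuranishi construction}\label{subsection: versal}

\begin{thm}\label{thm: versal}
Let $X$ be a compact complex manifold or a proper rigid space, let $K$ be an extension of $k$, and let $\cE\in\Perf(X_K)$. There are a closed subspace $U$ of an open subset of an affine space over $k$, a formally smooth morphism $U\to\cM_X$, and a point of $U(K)$ at which the family is isomorphic to $\cE$.
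\end{thm}
\begin{proof}
Take the data of Proposition \ref{prop: parametrix}. We choose a small radius $\rho\in|k^\times|$ and then a number $\eta>0$ which is small compared with $\rho$. The constants implicit in $O(\cdot)$ depend only on those data.

\medskip\noindent\emph{Step 1: spreading out.} Over $\C$ let $T=\{t_*\}$ be a point, let $H=q\cA^1$, and let all objects with a tilde be equal to those without.

Suppose now that $k$ is non-archimedean. Choose Schauder bases in the summands of $\cA$ and pass to the equivalent supremum norm. The norm of a vector or of an operator is then the supremum of the norms of its entries.

Approximate $e,a,h,q,\beta$ within $\eta$ by finite $K$-linear combinations of objects of the same kind defined over $k$. Since $q$ has finite rank, we can arrange that its approximation maps $\cA_K^1$ into $H_K$, where $H\subset\cA^1$ is a finite-dimensional coordinate subspace. Let $t_*\in K^N$ be the list of all coefficients which occur. Replacing the coefficients by variables gives polynomials $\tilde e,\tilde a,\tilde h,\tilde q,\tilde\beta$ on $\mathbb A^N_k$, with values in $\cA$ or in its bounded operators. Their values at $t_*$ are the chosen approximations.

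Let $f$ be any polynomial with such values. Its entries form a bounded subset of a finite-dimensional space of scalar polynomials. Choose among the entries a basis of their span whose determinant has absolute value at least half the supremum over all such bases. By Cramer's rule every entry is a linear combination of this basis with coefficients of absolute value at most $2$. Therefore an inequality $\|f(t_*)\|<c$ implies $\|f\|\leq2c$ on a neighbourhood of the image of $t_*$ in $\mathbb A^N_k$.

Put $\tilde\eps(u)=\tilde eu\tilde e$ and $\tilde D=\delta+[\tilde a,\cdot\,]$. We conclude that $t_*$ has an affinoid neighbourhood $T$ on which all the objects with a tilde have norm $O(1)$, while
\begin{equation}\label{eq: errors}
\tilde e^2-\tilde e,\quad\tilde\beta^2-\tilde\beta,\quad\tilde\eps\tilde a-\tilde a,\quad\mu(\tilde a),\quad\tilde D\tilde\eps\tilde h-\tilde\beta,\quad S:=\tilde\eps-\tilde\beta-\tilde h\tilde D-\tilde q
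\end{equation}
have norm $O(\eta)$. The iteration $u\mapsto3u^2-2u^3$ moves the components $\tilde e_i$ and the operator $\tilde\beta$ by $O(\eta)$ to exact idempotents over $\cO(T)$. Make this replacement, and then replace $\tilde a$ by $\tilde e\tilde a\tilde e$. Now the first three expressions in (\ref{eq: errors}) vanish, and the others are still $O(\eta)$.

\medskip\noindent\emph{Step 2: the slice.} Over $T$ consider the following equations for a cochain $v$ of degree one:
\begin{equation}\label{eq: slice}
\tilde\eps v=v,\qquad\tilde\beta v=0,\qquad\mu(\tilde a+v)=0.
\end{equation}
The last equation reads $\tilde Dv=-\mu(\tilde a)-v^2$. By the definition of $S$, a solution of (\ref{eq: slice}) therefore satisfies
\begin{equation}\label{eq: fixed}
v=z+Sv-\tilde h\big(\mu(\tilde a)+v^2\big)
\end{equation}
with $z=\tilde qv\in H$.

Regard $z$ as a free parameter in the ball of radius $\rho$ in $H$. The right hand side of (\ref{eq: fixed}) preserves the ball $\|v\|\leq2\rho$ and has Lipschitz constant $O(\rho)$ on it. The contraction principle, applied to bounded analytic functions of $(t,z)$, gives an analytic solution $v(t,z)$. At each field-valued point it is the only solution in this ball.

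Let $T^\circ$ be the interior of $T$. Let $U\subset T^\circ\times\{\|z\|<\rho\}$ be the closed subspace defined by (\ref{eq: slice}) for $v=v(t,z)$ together with $\tilde qv(t,z)=z$. Here an equation with values in a Banach space stands for the family of its scalar components, and any family of analytic functions generates a coherent ideal. The space $U$ has no boundary.

The images of the $\tilde e_i$ are graded vector bundles on $V_i\times U$, and $b=\tilde a+v(t,z)$ is a cochain on the cover $\cV\times U$. It satisfies $\mu(b)=0$, since this holds over every Artinian subspace of $U$. Write $D_b=\delta+[b,\cdot\,]$. By (\ref{eq: errors}), at every point of $U$ the operator
\begin{equation}\label{eq: transversal}
\tilde\beta D_b\tilde\eps\tilde h:\ \tilde\beta\cA^1\longrightarrow\tilde\beta\cA^1
\end{equation}
is within $O(\rho)$ of the identity, and hence invertible.

\medskip\noindent\emph{Step 3: the point $\cE$.} In this step we work over $K$ and evaluate everything at $t_*$. The element $g_0=\tilde ee+(1-\tilde e)(1-e)$ is within $O(\eta)$ of $1$, and it satisfies $\delta g_0=0$ and $g_0e=\tilde eg_0$. Hence $a_1=g_0ag_0^{-1}$ is a twisted complex on the image of $\tilde e$. It represents $\cE$ and is within $O(\eta)$ of $\tilde a$.

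For small $s\in\tilde\beta\cA_K^1$ the element $g=\tilde e+\tilde\eps\tilde hs$ is invertible in $\tilde e\cA^0_K\tilde e$. It transforms $a_1$ into the isomorphic twisted complex
$$
a_s=a_1+g^{-1}D_{a_1}\tilde\eps\tilde hs.
$$
On $\|s\|\leq\rho$ the map $s\mapsto\tilde\beta(a_s-\tilde a)-s$ has Lipschitz constant $O(\rho)$, and its value at $0$ is $O(\eta)$. So there is an $s$ of norm $O(\eta)$ with $\tilde\beta(a_s-\tilde a)=0$. Then $v_*=a_s-\tilde a$ solves (\ref{eq: slice}) and has norm $O(\eta)$. By uniqueness in (\ref{eq: fixed}), $u_*=(t_*,\tilde qv_*)$ is a point of $U(K)$ with $b(u_*)=a_s$.

We shrink $U$ around $u_*$ so that the maps $b_{ij}$ are quasi-isomorphisms. In the non-archimedean case this is possible because the support of the cone of $b_{ij}$ is closed in $V_{ij}\times U$ and $V_{ij}$ is compact. Over $\C$ we have $b(u_*)=a$, and we use the following observation. If $d\sigma+\sigma d=1$ with $\sigma$ bounded, and $d'$ is a differential close to $d$, then $d'\sigma+\sigma d'$ is invertible, so $d'$ is also contractible. Thus $b$ is a twisted complex. By Proposition \ref{prop: twisted} it defines a morphism $U\to\cM_X$ with fibre $\cE$ at $u_*$.

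We can also arrange that at every classical point of $U$ the complex $(\tilde\eps\cA,D_b)$ is quasi-isomorphic, by the inclusion, to the full endomorphism complex $C(\cV)$ in $\Tw(\cV)$. In the non-archimedean case the two are equal. Over $\C$, apply the observation to the cone of $r$, using Proposition \ref{prop: parametrix}(1). It shows that near $u_*$ the composite of the first two maps in
$$
C_b(\cV)\to C(\cV)\to C_b(\cU)\to C(\cU)
$$
is a quasi-isomorphism for the differential $D_b$. The composite of the last two is one by Proposition \ref{prop: twisted}. Hence all three maps are quasi-isomorphisms.

\medskip\noindent\emph{Step 4: formal smoothness.} Let $A'\to A$ be a small extension with kernel $J$ and residue field $k'$. Let $(t,z)\in U(A)$, and write $b$ for the corresponding twisted complex. Suppose we are given a perfect complex on $X_{A'}$ and an isomorphism from $b$ to its reduction. By Proposition \ref{prop: twisted} these are represented by a twisted complex $c$ on $\cV_{A'}$ and a closed homotopy equivalence $\psi:b\to c\otimes A$. A subscript $0$ will denote reduction to $k'$.

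Lift $t$ to $t'\in T^\circ(A')$ and evaluate the objects with a tilde at $t'$. Choose arbitrary lifts $b'\in\tilde\eps(\cA^1\otimes A')$ of $b$ and $\psi'$ of $\psi$. The defects
$$
\Omega=\mu(b'),\qquad\Gamma=\delta\psi'+c\psi'-\psi'b'
$$
are cochains over $k'$ with coefficients in $J$. They satisfy $D\Omega=0$ and $D\Gamma=-\psi_0\Omega$. If we add to $b'$ and $\psi'$ cochains $w$ and $\chi$ with coefficients in $J$, the defects change by $Dw$ and $D\chi-\psi_0w$. By Step 3, composition with $\psi_0$ is a quasi-isomorphism from $(\tilde\eps\cA_{k'},D_{b_0})$ to $\Hom(b_0,c_0)$. Its cone is acyclic, so we can make both defects vanish. Then $b'$ represents the given lift, compatibly with $\psi$.

The cochain $\tilde\beta(b'-\tilde a)$ lies in $J\otimes_{k'}\tilde\beta\cA^1_{k'}$. Since (\ref{eq: transversal}) is invertible, there is a $\xi\in J\otimes_{k'}\tilde\eps\cA^0_{k'}$ with $\tilde\beta(b'+D\xi-\tilde a)=0$. The twisted complexes $b'+D\xi$ and $b'$ are isomorphic through $\tilde e+\xi$, which is the identity modulo $J$. So we may assume that $v'=b'-\tilde a$ solves (\ref{eq: slice}).

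Put $z'=\tilde qv'$. Both $v'$ and $v(t',z')$ solve (\ref{eq: fixed}), and they agree modulo $J$. Their difference is killed by $1-S+\tilde h[v_0,\cdot\,]$, which is invertible. They are therefore equal, and $(t',z')\in U(A')$ is the required lift.
\end{proof}

\section{Moduli of perfect complexes}

\subsection{The stack of perfect complexes}\label{subsection: stack}

Lemma \ref{lemma: covers} is not available for singular complex spaces. We reduce them to manifolds by means of two lemmas. The first is a version of Mather's trick for finitely dominated spaces.

\begin{lemma}\label{lemma: retract}
A stack $F$ which has geometric diagonal and is a retract of a geometric stack $\cY$ is geometric.
\end{lemma}
\begin{proof}
Let $i:F\to\cY$ and $\pi:\cY\to F$ satisfy $\pi i\simeq\mathrm{id}$. Consider the stack $Q$ of pairs $(f,y)\in F\times\cY$ together with isomorphisms $y\simeq i(f)$ and $f\simeq\pi(y)$. Eliminating $f$ identifies $Q$ with the stack of fixed points of $i\pi$ on $\cY$, which is geometric. Eliminating $y$ identifies $Q$ with $F\times_{F\times F}F$. So $Q\to F$ is geometric and has a section. The section is a base change of the diagonal of $Q\to F$, hence it is geometric. Therefore $F$ is geometric.
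\end{proof}

\begin{lemma}\label{lemma: devissage}
Let $X$ be a compact complex space. There are connected compact complex manifolds $Y_j$, morphisms $p_j:Y_j\to X$, complexes $N_j\in\Perf(Y_j)$ and exact triangles
$$
G_j\longrightarrow G_{j-1}\longrightarrow Rp_{j*}N_j\qquad(1\leq j\leq n)
$$
with $G_0=0$ and $G_n=\cO_X$.
\end{lemma}
\begin{proof}
The objects which can occur as $G_n$ in such a sequence form a triangulated subcategory of $D^b_{\mathrm{coh}}(X)$. We show that it contains every coherent sheaf $G$, by induction on the dimension of the support $Z$. After filtering $G$ we may assume that it is a sheaf on the reduced space $Z$. Let $p:Y\to Z$ be a resolution of singularities. The coherent sheaf $p^*G$ is perfect on $Y$, and the cone of $G\to Rp_*p^*G$ has support of smaller dimension.
\end{proof}

\begin{thm}\label{thm: main}
Let $X$ be a compact complex space, or a proper rigid space over a complete, non-trivially valued non-archimedean field. Then each $\cM^\ell_X$ is geometric. In particular $\cM_X$ is locally geometric, with an atlas without boundary.
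\end{thm}
\begin{proof}
For complex manifolds and for rigid spaces this follows from Theorem \ref{thm: versal} and Proposition \ref{prop: criterion}.

Let $X$ be a compact complex space and take the data of Lemma \ref{lemma: devissage}. Choose $\ell'$ so that $Lp_j^*\cE\otimes N_j$ lies in $\cM_{Y_j}^{\ell'}$ whenever $\cE$ lies in $\cM^\ell_X$. We define stacks $\cY_j$ inductively, so that each $T$-point of $\cY_j$ determines a complex $H_j\in D^-_{\mathrm{coh}}(X\times T)$. Let $\cY_0$ be the point and $H_0=0$. A $T$-point of $\cY_j$ consists of a $T$-point of $\cY_{j-1}$, a complex $M_j\in\cM^{\ell'}_{Y_j}(T)$ and a morphism $H_{j-1}\to Rp_{j*}M_j$. We let $H_j$ be the fibre of this morphism. By (S2) the construction commutes with base change.

Let $f:Y_j\times T\to T$ be the projection and $d=\dim Y_j$. Adjunction and (S3) give
$$
\Map(H_{j-1},Rp_{j*}M_j)\simeq\Map(Q_j,\cO_T),\qquad Q_j=Rf_*\big(Lp_j^*H_{j-1}\otimes M_j^\vee\otimes\omega_{Y_j}[d]\big),
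$$
compatibly with base change. The complex $Q_j$ has coherent cohomology and is bounded above, with a bound independent of $T$. Locally it is a bounded above complex of finite free modules. Lemma \ref{lemma: linear}, applied to its dual, shows that $\cY_j\to\cY_{j-1}\times\cM^{\ell'}_{Y_j}$ is geometric. By the case of manifolds, $\cY_n$ is geometric.

An object of $D^-_{\mathrm{coh}}$ is perfect of Tor-amplitude in $[-\ell,\ell]$ near a point if and only if its derived fibre at that point lies in these degrees. Since $X$ is compact, the condition $H_n\in\cM^\ell_X(T)$ therefore defines an open substack $\cY\subset\cY_n$, and $H_n$ defines a morphism $\cY\to\cM^\ell_X$.

This morphism has a section. Given $\cE$, put $M_j=Lp_j^*\cE\otimes N_j$ and tensor the triangles of Lemma \ref{lemma: devissage} with $\cE$. The projection formula gives a point of $\cY$ with $H_j=\cE\otimes G_j$, so $H_n=\cE$. Thus $\cM^\ell_X$ is a retract of $\cY$. Its diagonal is geometric by Proposition \ref{prop: criterion}, and Lemma \ref{lemma: retract} finishes the proof.
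\end{proof}

\begin{coro}
Let $X$ be a proper analytic space.
\begin{enumerate}
\item Every perfect complex on $X$ is a fibre of an analytic family which is versal at all of its points, in the sense that its classifying morphism is smooth.
\item The vector bundles of a given rank on $X$ form a geometric analytic stack.
\end{enumerate}
\end{coro}
\begin{proof}
For (1) take an atlas over $\C$, and the family of Theorem \ref{thm: versal} in the non-archimedean case. For (2) note that the stack is open and closed in $\cM^0_X$.
\end{proof}

\begin{rmk}
The test spaces in this paper are classical. We do not discuss the derived enhancement of $\cM_X$.
\end{rmk}

\subsection{The Picard variety of a proper rigid space}\label{subsection: picard}

In this subsection $k$ is non-archimedean. To pass from a stack to a space we use the following theorem of Conrad and Temkin (\cite{CT}, Theorem 1.2.2). Let $R\rightrightarrows U$ be an \'etale equivalence relation of $k$-analytic spaces such that $R\to U\times U$ is a closed immersion. Then $U/R$ exists as a separated $k$-analytic space, and it is good and strictly analytic if $U$ is.

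\begin{thm}\label{thm: picard}
Let $X$ be a proper rigid space over $k$ with $H^0(X,\cO_X)=k$ and a point $o\in X(k)$. Then the functor $T\mapsto\Pic(X\times T)/\Pic(T)$ is represented by a separated, strictly $k$-analytic group without boundary. In particular it is represented by a rigid analytic group.
\end{thm}
\begin{proof}
Call the functor $P$. It classifies line bundles trivialized along $o\times T$. These have no automorphisms, because $H^0(X\times T,\cO)=\cO(T)$. The stack of line bundles is $P\times B\mathbb G_m$. So the spaces of Theorem \ref{thm: versal} give smooth morphisms $U\to P$ which jointly form an epimorphism. We may assume that each has constant relative dimension $d$. Put $R=U\times_PU$.

\medskip\noindent\emph{Step 1: the diagonal of $P$ is a closed immersion.} Since $P$ is a group, it suffices to treat the identity section. Let $\mathcal L\in P(T)$ with $T$ a small affinoid. Trivializing $\mathcal L$ amounts to giving sections $s$ of $\mathcal L$ and $s'$ of $\mathcal L^{-1}$ which equal $1$ along $o$, since then $ss'=1$. By (S2) such pairs are the solutions of a finite system of inhomogeneous linear equations over $\cO(T)$, compatibly with base change. A solution is unique if it exists. So the identity section pulls back to a closed subspace of the Zariski open set on which the matrix of the system is injective.

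It remains to show that the fibre $U_1\subset U$ over the identity is closed, for each chart $U$. It is smooth of dimension $d$, and locally it is Zariski open in a closed subspace. Hence $Z=\overline{U_1}\setminus U_1$ is a closed analytic subset of dimension less than $d$. The projections $R\to U$ are smooth, hence open, so $Z$ is stable under $R$. If $Z$ were non-empty it would contain a classical point together with its equivalence class, which has dimension $d$. So $Z$ is empty.

\medskip\noindent\emph{Step 2: \'etale charts.} Let $u\in U$ have completed residue field $K$. By Step 1 the fibre $\Phi$ of $R\to U$ over $u$ is a \emph{closed} subspace of $U_K$. It is smooth of dimension $d$ and contains the tautological $K$-point over $u$. Choose an affinoid neighbourhood $U_0$ of $u$ which is closed in a rational domain of the ambient affine space. Then $\Phi_0=\Phi\cap(U_0)_K$ is a non-empty affinoid.

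Embed $U_0$ in a closed unit polydisc over $k$. The usual proof of Noether normalization for $\Phi_0$ (\cite{BGR}, Section 6.1.2) uses only substitutions $z_i\mapsto z_i+z_m^{c_i}$, and these are defined over $k$. So there are $f_1,\dots,f_d\in\cO(U_0)$ which define a finite morphism $f$ from $\Phi_0$ to the unit polydisc $\mathbb B^d_K$.

Finiteness can be tested on reductions (\cite{BGR}, Section 6.3.5), so it survives small perturbations of the $f_i$. We may therefore take the $f_i$ to be rational functions, defined on an open neighbourhood of $U_0$. After adding small general $k$-linear combinations of the coordinates, we may also assume that $f$ is \'etale at the tautological point.

The connected component of $\Phi_0$ through that point maps onto $\mathbb B^d_K$, and it is \'etale outside the preimage of a proper closed analytic subset. Since $\mathbb B^d(k)$ is Zariski dense in $\mathbb B^d_K$, we can choose $c\in\mathbb B^d(k)$ outside this subset. Consider the open subset of $U$ on which the $f_i$ are defined and the $df_i$ form a basis of $\Omega_{U/P}$. There the morphism $U\to P\times\mathbb A^d$ is \'etale, so its subspace $U'=\{f=c\}$ is \'etale over $P$. By the choice of $c$, the space $U'$ contains a point equivalent to $u$.

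\medskip\noindent\emph{Step 3: the quotient.} The disjoint union $U''$ of the spaces $U'$ is \'etale and surjective over $P$. By Step 1, $U''\times_PU''$ is a closed \'etale equivalence relation on $U''$. The theorem of Conrad and Temkin shows that $P$ is represented by a separated, good, strictly analytic space. It has no boundary because $U''$ has none. The associated rigid space represents the functor on affinoids, and hence on all rigid spaces.
\end{proof}

We have kept $X$ fixed throughout. For a family $X\to S$ the proof would require contractions as in Lemma \ref{lemma: covers} which are linear over the functions on $S$, and we have not constructed these. We expect the result to remain true.

\begin{conj}
For a proper flat morphism $X\to S$ of analytic spaces, the stack of perfect complexes on the spaces $X\times_ST$ is locally geometric over $S$.
\end{conj}

\end{document}
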